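\documentclass[10pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=0.9in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\e}{\varepsilon}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newenvironment{myindentpar}[1]%
{\begin{list}{}{\setlength{\leftmargin}{#1}}\item[]}{\end{list}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Parabolic equations that are nondegenerate only for large gradients]{On the Harnack inequality for parabolic equations that are nondegenerate only where the gradient is large}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B45, 35B65, 35D40, 35K55, 35K65}
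\keywords{Harnack inequality, H\"older estimate, degenerate parabolic equations, sliding paraboloids}

\begin{document}

\begin{abstract}
We prove a Harnack inequality, a weak Harnack inequality and interior H\"older estimates for parabolic equations in non-divergence form with measurable coefficients whose diffusion is bounded from below only where the gradient is large. Elsewhere the diffusion may vanish identically. For large gradients it may grow like any nonnegative power of the gradient. This extends the elliptic theorem of Imbert and Silvestre to parabolic equations. The proof slides expanding generalized paraboloids under the logarithm of the solution and uses no covering lemma.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

We study interior estimates for parabolic equations in non-divergence form
\begin{equation}\label{eq}
u_t=a^{ij}u_{ij}+b
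\end{equation}
whose coefficients are merely measurable, may depend on $u$ and $Du$, and are known to be elliptic only at the points where $|Du|$ is large. A model is
\begin{equation}\label{model}
u_t=(|Du|-1)_+^{\kappa}\,\bar a^{ij}(x,t)u_{ij}+f(x,t),\qquad \kappa\geq 0,
\end{equation}
where $(\bar a^{ij})$ is measurable and uniformly elliptic and $f$ is bounded. For $\kappa=0$, the first factor means the characteristic function of $\{|Du|>1\}$. We show that the main estimates of the Krylov-Safonov theory hold for such equations.

Let us first recall the classical case. Suppose that $b=0$ and that the eigenvalues of $A=(a^{ij})$ lie between two positive constants $\lambda$ and $\Lambda$. Krylov and Safonov \cite{KS} proved that solutions of (\ref{eq}) are H\"older continuous, and that nonnegative solutions satisfy
$$u(x_0,t_0)\leq C(n,\lambda,\Lambda)\inf_{B_r(x_0)}u(\cdot,t_0+r^2)$$
in the interior of their domain; see L. Wang \cite{LW} for viscosity solutions. The proof has three ingredients.
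\begin{myindentpar}{1cm}
{\bf Measure estimate:} A nonnegative supersolution that is large on most of a cylinder is bounded from below at later times.\\
{\bf Doubling estimate:} A lower bound on a ball spreads to larger balls. This comes from a barrier.\\
{\bf Power decay estimate:} The first two estimates and a covering lemma give a power decay of the distribution function.
\end{myindentpar}
Following Cabr\'e \cite{Cab}, Savin \cite{Sa} and Y. Wang \cite{YW}, one can prove the measure estimate by sliding paraboloids from below. The equation bounds the Hessian at the contact points, and the area formula then shows that these points fill a set of definite measure. For (\ref{model}), this step fails, because there is no upper bound on the Hessian at a contact point with small gradient.

\subsection{On elliptic equations that hold only where the gradient is large}
After earlier work of Delarue \cite{De} on quasilinear equations, Imbert and Silvestre \cite{IS} proved the H\"older estimate and the Harnack inequality for functions that solve a uniformly elliptic equation only where $|Du|\geq\gamma$. They slide cusps with vertices in the set where $u$ is large, so that contact cannot occur at a vertex. Mooney \cite{M1} gave another proof, which allows an unbounded drift.

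In \cite{Le}, Le proves a doubling estimate for linearized Monge-Amp\`ere equations by sliding generalized paraboloids under $-(u+1)^{-\e}$ instead of $u$. The concave change of unknown produces a quadratic gradient term with a good sign, and this term restricts where contact can occur. The area formula then controls the measure of the set of vertices, and the equation is needed only at points of large gradient. This idea is the starting point of our proof.

\subsection{On the parabolic problem}
The theorem of \cite{IS} cannot be carried over verbatim. If $|\xi|<\gamma$, then
\begin{equation}\label{trivial}
u(x,t)=g(t)+\xi\cdot x
\end{equation}
has no points of large gradient, whatever the function $g$ is. Some condition at small gradients is therefore necessary. The natural one is that the equation is still degenerate parabolic there, with bounded coefficients. Even then the argument of \cite{IS} does not apply: $u$ may be large at a vertex at one time and small there soon afterwards.

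In divergence form the answer has long been known. The structure conditions
$$\mathbf A(x,t,u,\xi)\cdot\xi\geq\lambda|\xi|^{2+\kappa}-C,\qquad |\mathbf A(x,t,u,\xi)|\leq\Lambda|\xi|^{1+\kappa}+C$$
allow $\mathbf A$ to vanish for small $\xi$. Under these conditions, with $\kappa>0$, DiBenedetto \cite{DB1} proved the H\"older continuity of bounded solutions of $u_t=\operatorname{div}\mathbf A$. DiBenedetto, Gianazza and Vespri \cite{DGV} proved an intrinsic Harnack inequality; see Kuusi \cite{Ku} for supersolutions.

In non-divergence form, the closest result known to us is that of Arya and Julin \cite{AJ}. They prove intrinsic Harnack and weak Harnack inequalities when the diffusion is comparable to $|Du|^\kappa$, $\kappa>0$, for \emph{all} values of the gradient. The gradient estimates of Imbert, Jin and Silvestre \cite{IJS} concern equations without rough dependence on $(x,t)$. The recent Harnack inequalities of Bowman \cite{Bo} and Byun and Kim \cite{BK} treat other kinds of degeneracy, for elliptic equations. The adjoint method presented in \cite{LMM} uses a uniformly elliptic diffusion matrix. To our knowledge, H\"older estimates and Harnack inequalities for equations such as (\ref{model}) have remained open, even for $\kappa=0$.

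\subsection{Measure estimate via sliding paraboloids}
We describe the new step when $\kappa=0$. For each point $(y,s)$ at which $u$ is large, we keep the expanding profile
$$\mu-z^3,\qquad z=\frac{|x-y|}{\sqrt{t-s}},$$
below $\log u(\cdot,t)$, with the height $\mu=\mu(t)$ as large as possible. As in \cite{Le}, the quadratic gradient term keeps $z$ bounded at the contact points whenever $\mu$ is decreasing.

We do not try to avoid contact points with small gradient. Instead, we estimate the height that they cost. At a contact point we have $-\mu'(t)\leq Cz/(t-s)$. The gradient can be small only if $z\leq C(t-s)^{1/4}$, and in that range the loss is integrable in time. At all other contact points the Hessian is controlled. The area formula then bounds the total loss, integrated over all vertices $(y,s)$, by the measure of a set where $u$ lies between two comparable levels. Iterating over the levels gives the power decay without a covering lemma. A different covering-free proof of the uniformly elliptic theory was given by Mooney \cite{M2}.

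\subsection{Statement of the main results}
Fix $n\geq1$, $0<\lambda\leq\Lambda$ and $\kappa\geq0$. Let $\cM^-(M)=\lambda\trace M^+-\Lambda\trace M^-$ be Pucci's minimal operator. For $\gamma>0$, $\xi\in\R^n$ and a symmetric matrix $M$, we set
\begin{equation*}
\cP_\gamma^-(\xi,M)=
\begin{cases}
|\xi|^\kappa\left(\cM^-(M)-\Lambda|\xi|\right)&\text{if }|\xi|>\gamma,\\
-\Lambda\gamma^\kappa\left(\trace M^-+\gamma\right)&\text{if }|\xi|\leq\gamma,
\end{cases}
\qquad \cP_\gamma^+(\xi,M)=-\cP^-_\gamma(\xi,-M).
\end{equation*}
We consider continuous viscosity solutions, in the sense of Definition \ref{sol_def}, of
\begin{equation}\label{main}
\cP_\gamma^-(Du,D^2u)\leq u_t\leq\cP_\gamma^+(Du,D^2u).
\end{equation}
Solutions of (\ref{eq}) satisfy (\ref{main}) provided that, with $g=\max\{|Du|,\gamma\}$,
\begin{equation*}
0\leq A\leq\Lambda g^\kappa I_n,\qquad |b|\leq\Lambda g^{1+\kappa},\qquad\text{and}\qquad A\geq\lambda|Du|^\kappa I_n\quad\text{where }|Du|>\gamma.
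\end{equation*}
A bounded source term is included by increasing $\gamma$. In particular, (\ref{model}) is of this form.

Constants that depend only on $n,\lambda,\Lambda$ and $\kappa$ are called {\it universal}. They never depend on $\gamma$.

\begin{thm}[Harnack inequality]\label{Harnack_thm}
There are universal constants $C>1$ and $T>1$ with the following property. Let $u\geq0$ be a solution of (\ref{main}) in an open set $\Omega\subset\R^{n+1}$. Let $(x_0,t_0)\in\Omega$ and $0<r\leq1$, and assume that $u(x_0,t_0)\geq C\gamma r$. Set $\theta=r^{2+\kappa}u(x_0,t_0)^{-\kappa}$. If
$B_{10r}(x_0)\times(t_0-2\theta,t_0+2T\theta)\subset\Omega$, then
\begin{equation}\label{HI}
u(x_0,t_0)\leq C\inf_{B_r(x_0)}u(\cdot,t_0+T\theta).
\end{equation}
\end{thm}

For $r,\omega>0$ and a given point $(x_0,t_0)$, we write
$Q_r(\omega)=B_r(x_0)\times(t_0-r^{2+\kappa}\omega^{-\kappa},t_0)$.

\begin{thm}[H\"older estimate]\label{Holder_thm}
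There is a universal constant $\alpha\in(0,1)$ with the following property. Let $0<r\leq1$ and $\omega\geq\gamma r$. If $u$ is a solution of (\ref{main}) in $Q_r(\omega)$ with $\osc_{Q_r(\omega)}u\leq\omega$, then
\begin{equation}\label{Holder}
\osc_{Q_\rho(\omega)}u\leq2\omega\left(\frac\rho r\right)^\alpha\quad\text{for all }0<\rho\leq r.
\end{equation}
In particular, if $u$ is a bounded solution in $B_1\times(-1,0)$ and $\omega=\max\{1,\gamma,\osc u\}$, then
\begin{equation}\label{Holder2}
|u(x,t)-u(y,s)|\leq4\omega\left(|x-y|+\omega^{\frac{\kappa}{2+\kappa}}|t-s|^{\frac1{2+\kappa}}\right)^\alpha
\end{equation}
for all $(x,t),(y,s)\in B_{1/2}\times(-1/2,0)$.
\end{thm}

The weak Harnack inequality for supersolutions is Theorem \ref{decay_thm}.

\begin{rem}~
\begin{myindentpar}{0.8cm}
(i) When $\kappa=0$, Theorem \ref{Harnack_thm} gives
$u(x_0,t_0)\leq C\left(\inf_{B_r(x_0)}u(\cdot,t_0+Tr^2)+\gamma r\right)$.\\
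(ii) We have $\cP_\gamma^-\leq0\leq\cP_\gamma^+$ when $|\xi|\leq\gamma$. For time-independent functions, (\ref{main}) therefore imposes no condition at small gradients, and we recover the H\"older estimate and the Harnack inequality of \cite{IS}.\\
(iii) Solutions of $|Du|^\kappa\cM^-(D^2u)\leq u_t\leq-|Du|^\kappa\cM^-(-D^2u)$ satisfy (\ref{main}) for every $\gamma>0$. Thus the setting of \cite{KS} and \cite{AJ} is included.
\end{myindentpar}
\end{rem}

\begin{rem}
The restriction $u(x_0,t_0)\geq C\gamma r$ is necessary: $u=\gamma\max\{x_1,0\}$ solves (\ref{main}) and violates (\ref{HI}) at $x_0=re_1/2$. By (\ref{trivial}), both theorems fail if nothing is assumed at small gradients. We do not know whether an estimate in the space variables alone survives in that generality. We do not treat $\kappa<0$.
\end{rem}

The paper is organized as follows. Section \ref{Prelim_sec} collects notation and standard facts. The measure estimate, Lemma \ref{meas_lem}, is proved in Section \ref{measure_sec}, and the doubling estimate, Lemma \ref{double_lem}, in Section \ref{double_sec}. We combine them in Section \ref{decay_sec} to obtain the power decay estimate. Section \ref{Harnack_sec} contains the proofs of Theorems \ref{Harnack_thm} and \ref{Holder_thm}.

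\section{Preliminaries}\label{Prelim_sec}
In this section, we fix the notation and record the facts about viscosity supersolutions and semiconcave functions that we need.

\subsection{Notation}~\\
\begin{tabular}{lll}
$\quad B_r(y)$, $B_r$: && the open ball in $\R^n$ of radius $r$ centered at $y$, respectively at $0$,\\
$\quad D_a$: && the cylinder $B_a\times(0,a)$,\\
$\quad |E|$: && the Lebesgue measure of $E$,\\
$\quad Du$, $D^2u$, $\Delta u$: && the gradient, Hessian and Laplacian in the space variables,\\
$\quad \Sn$, $I_n$: && the symmetric $n\times n$ matrices and the identity matrix,\\
$\quad M^\pm$: && the positive and negative parts of $M\in\Sn$, so that $M=M^+-M^-$,\\
$\quad C$: && a universal constant that may change from line to line.
\end{tabular}

\subsection{Basic definitions}
\begin{defn}[Viscosity solution]\label{sol_def}
A continuous function $u$ on an open subset of $\R^{n+1}$ is a {\it supersolution} if
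$$\varphi_t\geq\cP_\gamma^-(D\varphi,D^2\varphi)$$
at every local minimum point of $u-\varphi$, whenever $\varphi$ is $C^2$ in $x$ and $C^1$ in $t$. It is a {\it solution} of (\ref{main}) if both $u$ and $-u$ are supersolutions.
\end{defn}

A function of $X$ is {\it semiconcave} if it becomes concave after subtracting $N|X|^2$ for some constant $N$. Semiconcave functions on open sets are locally Lipschitz.

\subsection{Some useful facts}
Suppose that $P,Q\in\Sn$ are nonnegative. Since $\cM^-$ is superadditive and $\trace(P-Q)^-\leq\trace Q$, we have
\begin{align}
\cM^-(P-Q)&\geq\lambda\trace P-\Lambda\trace Q,\label{Pucci}\\
\cP_\gamma^-(\xi,P-Q)&\geq-\Lambda g^\kappa(\trace Q+g)\quad\text{for all }g\geq\max\{|\xi|,\gamma\}.\label{crude}
\end{align}

\begin{lem}[Rescaling]\label{res_lem}
Let $u$ be a supersolution with parameter $\gamma$. Let $0<r\leq1$, $\omega>0$ and $k\in\R$. Then
$$\tilde u(x,t)=\omega^{-1}\left[u(x_0+rx,t_0+r^{2+\kappa}\omega^{-\kappa}t)-k\right]$$
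is a supersolution with any parameter $\tilde\gamma\geq\gamma r/\omega$. The same holds for solutions.
\end{lem}
\begin{proof}
For $\tilde\gamma=\gamma r/\omega$, a direct computation gives the required inequality with the first order term multiplied by $r\leq1$. By (\ref{crude}), $\cP_\gamma^-$ is nonincreasing in $\gamma$.
\end{proof}

\begin{lem}[Inf-convolution]\label{inf_lem}
Let $u\geq0$ be a supersolution in $\Omega$ and let $\Sigma\subset\Omega$ be compact. Then, in a neighborhood of $\Sigma$, $u$ is the increasing limit of nonnegative supersolutions that are semiconcave in $(x,t)$.
\end{lem}
\begin{proof}
Let $\Sigma'\subset\Omega$ be a compact neighborhood of $\Sigma$ and set
$$u_k(X)=\min_{X'\in\Sigma'}\left(u(X')+k|X-X'|^2\right),\qquad X\in\R^{n+1}.$$
These functions are nonnegative and semiconcave, and they increase to $u$ on $\Sigma'$. If $k$ is large and $X$ is near $\Sigma$, the minimum is attained in the interior of $\Sigma'$. A test function for $u_k$ at $X$ then becomes a test function for $u$ after a translation.
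\end{proof}

We use Aleksandrov's theorem in the following form; see \cite[Chapter 6]{EG}. At almost every point, a semiconcave function has a second order Taylor expansion, and its gradient is approximately differentiable with differential equal to the Hessian of that expansion. A supersolution satisfies $u_t\geq\cP_\gamma^-(Du,D^2u)$ wherever it has a second order expansion in $(x,t)$, because $\cP_\gamma^-$ is continuous in $M$.

\begin{lem}[Gradient on the contact set]\label{contact_lem}
Let $w$ be semiconcave in $B_3\subset\R^n$ and let $\Gamma\subset\overline{B_2}$. Suppose that at each point of $\Gamma$, $w$ is touched from below in $B_3$ by a $C^2$ function, and that the Hessians of these functions are uniformly bounded. Then $w$ is differentiable at each point of $\Gamma$, and $Dw$ is Lipschitz on $\Gamma$.
\end{lem}
\begin{proof}
At $x\in\Gamma$, $w$ is touched by paraboloids from both sides. Hence it is differentiable at $x$, and
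$$|w(x')-w(x)-Dw(x)\cdot(x'-x)|\leq N|x'-x|^2\quad\text{for all }x'\in B_3,$$
with $N$ independent of $x$. If $x_1,x_2\in\Gamma$ and $d=|x_1-x_2|\leq1/2$, the tangent planes at $x_1$ and $x_2$ differ by at most $5Nd^2$ on $B_d(x_1)$. Thus $|Dw(x_1)-Dw(x_2)|\leq5Nd$. Since $Dw$ is bounded on $\Gamma$, the lemma follows.
\end{proof}

\section{Measure estimate and sliding expanding paraboloids}\label{measure_sec}
In this section, we prove the main estimate of the paper. It says that either a superlevel set produces a ball of positivity, or its measure is controlled by that of the next band of levels.

\begin{lem}[Measure estimate]\label{meas_lem}
There are universal constants $\sigma,c_0,\gamma_0\in(0,1)$ and $C_0>1$ with the following property. Let $\gamma\leq\gamma_0$, and let $u\geq0$ be a semiconcave supersolution in a neighborhood of $\overline{B_3}\times[0,2]$. Let $h\geq1$ and $1\leq a<a+\delta\leq2$. Then at least one of the following holds.
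\begin{myindentpar}{1cm}
(i) There are $y\in B_2$ and $t_1\in(0,2)$ such that $u(\cdot,t_1)\geq\sigma h$ in $B_{c_0\delta}(y)$.\\
(ii) $|\{u\geq h\}\cap D_a|\leq C_0\,|\{\sigma h\leq u<h\}\cap D_{a+\delta}|$.
\end{myindentpar}
\end{lem}

\begin{proof}[Proof of Lemma \ref{meas_lem}]
We first fix the constants. Let
$$m=1+\frac2{1+\kappa}\in(1,3],\qquad z_1=\left(\frac{72n\Lambda}\lambda\right)^{1/m}>4,\qquad\sigma=\frac12e^{-1-z_1^m}.$$
The exponent $m$ is chosen so that $(m-1)\kappa+m-2=1$. Choose $c_0\in(0,1)$ with
\begin{equation}\label{c0}
c_0\left(\log\frac1\sigma\right)^{1/m}\leq1,\qquad16c_0^{2+\kappa}\leq\lambda\left(\frac\sigma2\right)^\kappa.
\end{equation}
Let $\eta\in(0,1)$ be a small universal constant, to be fixed below, and let $\gamma_0=\sigma\eta/2$. None of the constants $C$, $C_1$ in this proof depends on $\eta$.

Set $\tau_*=\delta^{2+\kappa}h^{-\kappa}\leq\delta$. For $0<\tau\leq\tau_*$ and $\xi\in\R^n$, define
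$$\rho=c_0(h^\kappa\tau)^{\frac1{2+\kappa}},\qquad\zeta=(\eta\rho)^{\frac1{m-1}},\qquad z=\left(\frac{|\xi|^2}{\rho^2}+\zeta^2\right)^{1/2},\qquad\Psi(\xi,\tau)=z^m.$$
Note that $\rho\leq\rho(\tau_*)=c_0\delta$ and $\zeta\leq1$. The term $\zeta^2$ rounds off the vertex. With $K=z^{m-2}\rho^{-2}$, we have
$$D\Psi=mK\xi,\qquad D^2\Psi=mK\left(I_n+(m-2)\frac{\xi\otimes\xi}{z^2\rho^2}\right),\qquad|\partial_\tau(z^2)|\leq\frac{z^2}\tau.$$
It follows that
\begin{equation}\label{Psi}
\min\{1,m-1\}KI_n\leq D^2\Psi\leq6KI_n,\qquad|D\Psi|\leq\frac{3z^{m-1}}\rho,\qquad|\Psi_\tau|\leq\frac{2z^m}\tau.
\end{equation}
In particular, $D\Psi(\cdot,\tau)$ is a smooth diffeomorphism of $\R^n$. The choices of $m$ and $\rho$ give the identity
\begin{equation}\label{speed}
\left(\frac{hz^{m-1}}\rho\right)^\kappa K=\frac z{c_0^{2+\kappa}\tau}.
\end{equation}

Let $w=\log(u/h+\sigma)$. This function is semiconcave and $w\geq\log\sigma$. {\it For each vertex $(y,s)$ and each later time $t$, we slide $-\Psi(\cdot-y,t-s)$ upward until it touches the graph of $w(\cdot,t)$.} The height reached is
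$$\mu(y,s,t)=\min_{x\in\overline{B_3}}\left[w(x,t)+\Psi(x-y,t-s)\right],\qquad 0<s<a,\quad0<t-s\leq\tau_*.$$
The function $\mu$ is locally Lipschitz. We call a triple $(y,s,t)$ {\it active} if $(y,s)\in D_a$, $0<t-s<\tau_*$, $-1<\mu<0$, and $\mu_t$ exists and is negative there.

Let $(y,s,t)$ be active and let $x$ be any point where the minimum is attained. We evaluate $\rho,\zeta,z,K$ and $\Psi$ at $(\xi,\tau)=(x-y,t-s)$, and we write $v=u(x,t)+\sigma h$. The contact point $x$ is called {\it inner} if $|x-y|<\zeta\rho$, and {\it outer} otherwise. We make the following claims.

\medskip\noindent
{\bf Claim 1.} We have $x\in B_{a+\delta}$, $z\rho\leq1$, $\sigma h\leq v<h$, and
\begin{equation}\label{test}
v(\mu_t-\Psi_\tau)\geq\cP_\gamma^-\left(-vD\Psi,\;v(D\Psi\otimes D\Psi-D^2\Psi)\right).
\end{equation}
{\bf Claim 2.} If $x$ is inner, then $-\mu_t\leq C_1\zeta/\tau$, with $C_1$ universal.\\
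{\bf Claim 3.} If $x$ is outer, then
$$z<z_1,\qquad\sigma h\leq u(x,t)<h,\qquad-\mu_t\leq\frac{Cz}\tau,\qquad\frac12z^{m-1}\leq\rho|D\Psi|\leq3z^{m-1}.$$
{\bf Claim 4.} If $x$ is outer and $u$ has a second order Taylor expansion at $(x,t)$, then
$$0\leq D^2w(x,t)+D^2\Psi\leq CD^2\Psi.$$

Assuming the claims for the moment, we complete the proof. Suppose that (i) fails, and let $E=\{u\geq h\}\cap D_a$. Fix $(y,s)\in E$. Since $w(y,s)>0$, $w$ is continuous, and $\Psi(\xi,\tau)\geq(|\xi|/\rho)^m$, we have $\mu(y,s,t)>0$ for $t$ close to $s$.

On the other hand, $\mu(y,s,s+\tau_*)\leq-1$. Otherwise, as $z(\xi,\tau_*)\leq\sqrt2<z_1$ for $|\xi|<c_0\delta$, we would have
$$e^{w(\cdot,s+\tau_*)}>e^{-1-z_1^m}=2\sigma\quad\text{in }B_{c_0\delta}(y),$$
and this gives (i). Thus $\mu(y,s,\cdot)$ crosses the interval $(-1,0)$ downward.

Define the Borel function
$$G(y,s,t)=\max\left\{-\mu_t-\frac{C_1\zeta}\tau,0\right\}\quad\text{at active triples},\qquad G=0\quad\text{elsewhere}.$$
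Since $\zeta$ is a constant multiple of $\tau^{(1+\kappa)/(4+2\kappa)}$, we have
$$\int_0^{\tau_*}\frac\zeta\tau\,d\tau=\frac{2(2+\kappa)}{1+\kappa}\,\zeta(\tau_*)\leq4\eta^{1/2}.$$
We now fix $\eta$ so that $4C_1\eta^{1/2}\leq1/2$. Then $\int G(y,s,t)\,dt\geq1/2$ for every $(y,s)\in E$, and hence
\begin{equation}\label{lower}
|E|\leq2\iiint G(y,s,t)\,dy\,ds\,dt.
\end{equation}

We estimate the right hand side by the area formula. For almost every $t$, $u$ has a second order expansion at $(x,t)$ for almost every $x$. Fix such a $t$, and fix $s\in(0,a)$ with $0<\tau=t-s<\tau_*$. Let $\Gamma$ be the compact set of points of $\overline{B_2}$ that attain the minimum in $\mu(y,s,t)$ for some $y\in\overline{B_2}$.

By Lemma \ref{contact_lem}, $Dw(\cdot,t)$ exists and is Lipschitz on $\Gamma$. The relation $Dw(x,t)=-D\Psi(x-y,\tau)$ therefore determines the vertex as a Lipschitz function $y=Y(x)$ of $x\in\Gamma$. Differentiating this relation gives
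$$DY=(D^2\Psi)^{-1}(D^2w+D^2\Psi)\quad\text{almost everywhere in }\Gamma.$$
By Claim 1, $Y(\Gamma)$ contains every $y$ with $G(y,s,t)>0$.

If $x\in\Gamma$ and $G(Y(x),s,t)>0$, then $x$ is outer by Claim 2. By Claims 1 and 3, such a point lies in
$$S_t=\{x\in B_{a+\delta}:\sigma h\leq u(x,t)<h\},$$
and it satisfies
$$G(Y(x),s,t)\leq\frac C\tau F(\rho|Dw(x,t)|),\qquad\text{where}\quad F(\ell)=\begin{cases}\ell^{1/(m-1)}&\text{if }0\leq\ell\leq3z_1^{m-1},\\0&\text{otherwise}.\end{cases}$$
By Claim 4, $|\det DY|\leq C$ at almost every such point. The area formula yields
\begin{equation}\label{area}
\int G(y,s,t)\,dy\leq\int_\Gamma G(Y(x),s,t)|\det DY|\,dx\leq\frac C\tau\int_{S_t}F(\rho(\tau)|Dw(x,t)|)\,dx.
\end{equation}
The set $S_t$ does not depend on $s$. Moreover, $d\tau/\tau=(2+\kappa)\,d\rho/\rho$, so for every $p\geq0$,
$$\int_0^{\tau_*}F(\rho(\tau)p)\,\frac{d\tau}\tau\leq(2+\kappa)\int_0^\infty F(\ell)\,\frac{d\ell}\ell\leq C.$$
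We integrate (\ref{area}) first in $s$ and then in $t\in(0,a+\delta)$. Together with (\ref{lower}), this gives
$$|E|\leq C\int_0^{a+\delta}|S_t|\,dt,$$
which is (ii). It remains to prove the claims.

\medskip\noindent
{\it Proof of Claim 1.} From $w\geq\log\sigma$ and $\mu<0$, we get $z^m=\mu-w(x,t)<\log(1/\sigma)$. By (\ref{c0}), $|x-y|\leq z\rho\leq\delta\leq1$. Hence $x\in B_{a+\delta}$. Since $v=he^{w(x,t)}$ and $w(x,t)\leq\mu<0$, we also have $\sigma h\leq v<h$.

As $\mu(y,s,\cdot)$ is differentiable at $t$, there is a $C^1$ function $\tilde\mu\leq\mu(y,s,\cdot)$ near $t$ with the same value and the same derivative at $t$. The function
$$\varphi(x',t')=h\exp\left(\tilde\mu(t')-\Psi(x'-y,t'-s)\right)-\sigma h$$
touches $u$ from below at $(x,t)$. The supersolution inequality for $\varphi$ is (\ref{test}).

\medskip\noindent
{\it Proof of Claim 2.} Here $\zeta\leq z\leq\sqrt2\,\zeta$ and $\zeta^{m-1}=\eta\rho$. Set $g=3hz^{m-1}/\rho$. By (\ref{Psi}), $v|D\Psi|\leq g$. Also $g\geq3h\eta\geq\gamma$. Since $z\rho\leq1$, we have $g/v\leq3K/\sigma$. Using (\ref{test}), (\ref{crude}), (\ref{Psi}) and (\ref{speed}), we find
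$$-\mu_t\leq|\Psi_\tau|+\Lambda g^\kappa\left(\Delta\Psi+\frac gv\right)\leq\frac{2z^m}\tau+Cg^\kappa K\leq\frac{Cz}\tau\leq\frac{C_1\zeta}\tau.$$

\medskip\noindent
{\it Proof of Claim 3.} Here $|x-y|\geq z\rho/\sqrt2$. Together with (\ref{Psi}), this gives
$$\frac12z^{m-1}<\rho|D\Psi|\leq3z^{m-1}.$$
In particular,
$$v|D\Psi|>\frac{\sigma h\zeta^{m-1}}{2\rho}=\frac{\sigma h\eta}2\geq\gamma,$$
so the gradient at an outer contact point is large. By (\ref{speed}), the quantity $W=(v|D\Psi|)^\kappa K$ satisfies
\begin{equation}\label{W}
\left(\frac\sigma2\right)^\kappa\frac z{c_0^{2+\kappa}\tau}\leq W\leq3^\kappa\frac z{c_0^{2+\kappa}\tau}.
\end{equation}
From (\ref{Psi}) and $z\rho\leq1$, we have
\begin{equation}\label{terms}
\Delta\Psi+|D\Psi|\leq9nK,\qquad|D\Psi|^2\geq\frac14z^mK.
\end{equation}
Thus (\ref{test}) and (\ref{Pucci}) give
\begin{equation}\label{key}
\mu_t-\Psi_\tau\geq W\left(\frac\lambda4z^m-9n\Lambda\right).
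\end{equation}

Suppose that $z\geq z_1$. Then the expression in parentheses is at least $\lambda z^m/8$. By (\ref{W}) and (\ref{c0}), the right hand side of (\ref{key}) is at least $2z^{m+1}/\tau$. The left hand side is less than $2z^m/\tau$, because $\mu_t<0$. This is impossible, so $z<z_1$.

It follows that $v=he^{\mu-z^m}>2\sigma h$, and hence $\sigma h<u(x,t)<h$. Finally, (\ref{key}), (\ref{W}) and $z^m\leq Cz$ give
$$-\mu_t\leq\frac{2z^m}\tau+9n\Lambda W\leq\frac{Cz}\tau.$$

\medskip\noindent
{\it Proof of Claim 4.} The function
$$(x',t')\mapsto w(x',t')+\Psi(x'-y,t'-s)-\mu(y,s,t')$$
is nonnegative and vanishes at $(x,t)$. Therefore, at $(x,t)$,
$$Dw=-D\Psi,\qquad P:=D^2w+D^2\Psi\geq0,\qquad w_t=\mu_t-\Psi_\tau\leq\frac{2z^m}\tau.$$
At this point,
$$u_t=vw_t,\qquad Du=-vD\Psi,\qquad D^2u=v(P+D\Psi\otimes D\Psi-D^2\Psi).$$
We saw in the proof of Claim 3 that $|Du|>\gamma$. The supersolution inequality, (\ref{Pucci}) and (\ref{terms}) then give
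$$\frac{2z^m}\tau\geq w_t\geq W\left(\frac{\lambda\trace P}K-9n\Lambda\right).$$
By (\ref{W}) and $z<z_1$, we obtain $\trace P\leq C(1+z^{m-1})K\leq CK$. The claim now follows from the lower bound for $D^2\Psi$ in (\ref{Psi}).
\end{proof}

\section{Doubling estimate}\label{double_sec}
In this section, we spread positivity from a small ball to a ball of unit size. We use a self-similar barrier, in the manner of DiBenedetto \cite{DB2}. Ellipticity is needed only near the edge of its support, where its gradient is large.

\begin{lem}[Doubling estimate]\label{double_lem}
There is a universal constant $q\geq1$ with the following property. For every $\beta>0$ there are $T>2$ and $\e>0$, depending only on $\beta,n,\lambda,\Lambda$ and $\kappa$, such that the following holds. Let $\gamma\leq\e$, and let $u\geq0$ be a supersolution in $B_{10}\times(-2,T+1)$. Suppose that
$$u(\cdot,t_1)\geq\beta r^{-q}\quad\text{in }B_r(y)$$
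for some $y\in B_2$, $t_1\in[-1,2]$ and $r\in(0,1]$. Then $u\geq\e$ in $B_1\times[T,T+1)$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{double_lem}]
Fix $N\geq1$ with $\lambda N\geq(2n+14)\Lambda+1$. Set
$$c_1=\frac12(Ne^{-N})^\kappa,\qquad c_2=e^{-N/4}-e^{-N},$$
and choose $q\geq1$ so that
\begin{equation}\label{q}
c_1(qc_2-N)\geq(2n+7)\Lambda N^{1+\kappa}.
\end{equation}
Let $d=2+\kappa+q\kappa$ and $\nu=dc_1\beta^\kappa$. If $\kappa=0$, then $\nu=1$. If $\kappa>0$, we decrease $\beta$ so that $\nu\leq1$. Define
$$T=2+\frac{6^d}\nu,\qquad\e=\beta\,7^{-q-1}\min\left\{c_2,\frac12Ne^{-N}\right\}.$$
For $t_1\leq t<T+1$, let
$$R(t)=\left(r^d+\nu(t-t_1)\right)^{1/d},\qquad H(t)=\beta R(t)^{-q}.$$
Then $R^d\leq6^d+5\leq7^d$, and $R\geq6$ for $t\geq T$. We also have
\begin{equation}\label{RH}
R'=c_1H^\kappa R^{-1-\kappa},\qquad\gamma<Ne^{-N}\frac HR.
\end{equation}
Consider the barrier
$$\varphi(x,t)=H\left(e^{-N|Z|^2}-e^{-N}\right),\qquad Z=\frac{x-y}R.$$
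Write $\chi=e^{-N|Z|^2}$ and $\Theta=H^{1+\kappa}R^{-2-\kappa}$. We compute
$$|D\varphi|=2N|Z|\chi\frac HR,\qquad D^2\varphi=\chi\frac H{R^2}\left(4N^2Z\otimes Z-2NI_n\right),$$
$$\varphi_t=c_1\Theta\left(2N|Z|^2\chi-q(\chi-e^{-N})\right).$$
{\bf Claim.} $\varphi_t\leq\cP_\gamma^-(D\varphi,D^2\varphi)$ wherever $|Z|\leq1$.

\noindent
{\bf Case 1:} $1/2\leq|Z|\leq1$. By (\ref{RH}), $|D\varphi|\geq Ne^{-N}H/R>\gamma$. Using (\ref{Pucci}) and $R\leq7$, we find
$$\cP_\gamma^-(D\varphi,D^2\varphi)\geq|D\varphi|^\kappa\chi\frac H{R^2}\left(\lambda N^2-(2n+14)\Lambda N\right)\geq2c_1N\chi\Theta\geq\varphi_t.$$
{\bf Case 2:} $|Z|<1/2$. Both $|D\varphi|$ and $\gamma$ are at most $g=NH/R$. By (\ref{crude}) and (\ref{q}),
$$\cP_\gamma^-(D\varphi,D^2\varphi)\geq-(2n+7)\Lambda N^{1+\kappa}\Theta\geq c_1\Theta(N-qc_2)\geq\varphi_t.$$
This proves the Claim.

We have $\varphi\leq u$ at time $t_1$, and $\varphi\leq0$ outside $B_9$. Suppose that $\varphi>u$ somewhere at a later time. Then, for some $t_2<T+1$ and some small $\delta>0$, the function $u-\varphi+\delta/(t_2-t)$ has a negative minimum over $\overline{B_9}\times[t_1,t_2)$. At a minimum point we have $\varphi>0$, so $|Z|<1$ and $t>t_1$. The supersolution inequality gives
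$$\varphi_t-\frac\delta{(t_2-t)^2}\geq\cP_\gamma^-(D\varphi,D^2\varphi),$$
which contradicts the Claim. Hence $u\geq\varphi$.

If $x\in B_1$ and $t\in[T,T+1)$, then $|Z|\leq1/2$. Therefore $u(x,t)\geq c_2\beta7^{-q}\geq\e$.
\end{proof}

\section{Power decay estimate}\label{decay_sec}
In this section, we iterate Lemma \ref{meas_lem} over the levels and obtain the weak Harnack inequality. We state it at unit scale. Lemma \ref{res_lem} gives the version on intrinsic cylinders.

\begin{thm}[Weak Harnack inequality]\label{decay_thm}
There are universal constants $T_0>2$, $\e_0,\e_1\in(0,1)$ and $C_2>1$ with the following property. Let $\gamma\leq\e_0$, and let $u\geq0$ be a supersolution in $B_{10}\times(-2,T_0+1)$. If $u<\e_0$ at some point of $B_1\times[T_0,T_0+1)$, then
$$|\{u>\ell\}\cap D_1|\leq C_2\ell^{-\e_1}\quad\text{for all }\ell>0.$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{decay_thm}]
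Let $T_0$ and $\e$ be the constants of Lemma \ref{double_lem} for $\beta=1$, and let $\e_0=\min\{\e,\gamma_0\}$. Let $u_k\uparrow u$ be the approximations given by Lemma \ref{inf_lem} near $\overline{B_3}\times[0,2]$. Fix $k$ and an integer $J\geq1$, and set
$$\delta=\frac1J,\qquad a_j=1+j\delta,\qquad h_j=\sigma^{j-J}(c_0\delta)^{-q},\qquad V_j=|\{u_k\geq h_j\}\cap D_{a_j}|\qquad(0\leq j\leq J).$$
{\bf Claim.} $V_{j+1}\geq(1+C_0^{-1})V_j$ for $0\leq j<J$.

To see this, apply Lemma \ref{meas_lem} to $u_k$ with $h=h_j$ and $a=a_j$. If alternative (i) held, then
$$u(\cdot,t_1)\geq u_k(\cdot,t_1)\geq\sigma h_j\geq(c_0\delta)^{-q}\quad\text{in }B_{c_0\delta}(y).$$
Lemma \ref{double_lem} would give $u\geq\e_0$ in $B_1\times[T_0,T_0+1)$, contrary to our assumption. So alternative (ii) holds, and
$$V_{j+1}\geq V_j+|\{h_{j+1}\leq u_k<h_j\}\cap D_{a_{j+1}}|\geq(1+C_0^{-1})V_j.$$
This proves the Claim.

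Since $V_J\leq|D_2|$, we obtain $V_0\leq(1+C_0^{-1})^{-J}|D_2|$. Moreover, $J\leq2^J$ gives $h_0\leq M^J$, where $M=\sigma^{-1}(2/c_0)^q$. Letting $k\to\infty$, we find
$$|\{u>M^J\}\cap D_1|\leq(1+C_0^{-1})^{-J}|D_2|\quad\text{for all }J\geq1.$$
The theorem follows with $\e_1=\log(1+C_0^{-1})/\log M$.
\end{proof}

\section{H\"older estimate and Harnack inequality}\label{Harnack_sec}
In this section, we prove the two main theorems. The H\"older estimate comes first, since it is used in the proof of the Harnack inequality. We follow the intrinsic scaling method of DiBenedetto \cite{DB1,DB2} and the choice of a maximal point that goes back to Krylov and Safonov \cite{KS}.

\begin{proof}[Proof of Theorem \ref{Holder_thm}]
Let $T_0,\e_0,\e_1,C_2$ be as in Theorem \ref{decay_thm}. Choose universal constants $H\geq2$ and $L\geq10$ such that
$$C_2(H/3)^{-\e_1}<\frac{|D_1|}2,\qquad L\geq\frac H{\e_0},\qquad L^{2+\kappa}\geq(T_0+3)H^\kappa.$$
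Set $\vartheta=1-\e_0/H\in[1/2,1)$.

\smallskip\noindent
{\bf Claim.} Under the hypotheses of the theorem, $\osc_{Q_{r/L}(\omega)}u\leq\vartheta\omega$.

Let $\theta=(r/L)^{2+\kappa}(\omega/H)^{-\kappa}$ and consider
$$\tilde u(x,t)=\frac H\omega\left[u\left(x_0+\frac rLx,\;t_0+\theta(t-T_0-1)\right)-\inf_{Q_r(\omega)}u\right].$$
By the choice of $L$, the function $\tilde u$ is defined in $B_{10}\times(-2,T_0+1)$, and $0\leq\tilde u\leq H$ there. Since $\gamma rH/(L\omega)\leq\e_0$, Lemma \ref{res_lem} shows that $\tilde u$ and $H-\tilde u$ are supersolutions with parameter $\e_0$.

One of these two functions exceeds $H/3$ on at least half of $D_1$. By Theorem \ref{decay_thm} and the choice of $H$, that function is at least $\e_0$ in $B_1\times[T_0,T_0+1)$. Thus the oscillation of $u$ in $B_{r/L}(x_0)\times(t_0-\theta,t_0)$ is at most $\vartheta\omega$. This cylinder contains $Q_{r/L}(\omega)$, so the Claim is proved.

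Now let $r_k=(2L)^{-k}r$ and $\omega_k=\vartheta^k\omega$. Since $\vartheta\geq1/2$, we have
$$\gamma r_k\leq\omega_k,\qquad Q_{r_{k+1}}(\omega_{k+1})\subset Q_{r_k/L}(\omega_k).$$
By induction, the Claim gives $\osc_{Q_{r_k}(\omega_k)}u\leq\omega_k$ for all $k\geq0$. Define $\alpha\in(0,1)$ by $(2L)^{-\alpha}=\vartheta$. If $r_{k+1}<\rho\leq r_k$, then $Q_\rho(\omega)\subset Q_{r_k}(\omega_k)$ and $\omega_k\leq2\omega(\rho/r)^\alpha$. This proves (\ref{Holder}).

To prove (\ref{Holder2}), assume that $s\leq t$, and let $\ell$ be the quantity in parentheses there. If $\ell\geq1/2$, the estimate is trivial. Otherwise, apply (\ref{Holder}) with $(x_0,t_0)=(x,t)$ and $r=1/2$, let $\rho\downarrow\ell$, and use the continuity of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Harnack_thm}]
Let $q$ be as in Lemma \ref{double_lem}. Choose a universal $\rho_0\in(0,1)$ with $2\rho_0^\alpha\leq2^{-q-1}$. Let $T$ and $\e$ be the constants of Lemma \ref{double_lem} for $\beta=2^{-q-1}\rho_0^q$, and let $C=\max\{2,1/\e\}$.

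By Lemma \ref{res_lem} with $\omega=u(x_0,t_0)$, we may assume that $u\geq0$ is a solution in $B_{10}\times(-2,2T)$, with $u(0,0)=1$ and $\gamma\leq1/C$. We must show that $u(\cdot,T)\geq\e$ in $B_1$.

For $0\leq a<1$, let $\Sigma_a=\overline{B_a}\times[-a^{2+\kappa},0]$. The inequality
$$\max_{\Sigma_a}u\geq(1-a)^{-q}$$
holds for $a=0$ and fails for $a$ close to $1$. By continuity, there is a largest $a_0\in[0,1)$ for which it holds. Let $r_1=(1-a_0)/2$ and $\omega=r_1^{-q}\geq1$. Then there is a point $(y,t_1)\in\Sigma_{a_0}$ such that
$$u(y,t_1)\geq2^{-q}\omega,\qquad\text{while}\qquad0\leq u\leq\omega\quad\text{in }\Sigma_{a_0+r_1}.$$
Since $a_0^{2+\kappa}+r_1^{2+\kappa}\leq(a_0+r_1)^{2+\kappa}$, the cylinder $Q_{r_1}(\omega)$ with top center $(y,t_1)$ lies in $\Sigma_{a_0+r_1}$. Also $\gamma r_1\leq\omega$. By Theorem \ref{Holder_thm}, the oscillation of $u$ in $Q_{\rho_0r_1}(\omega)$ is at most $2^{-q-1}\omega$. By continuity,
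$$u(\cdot,t_1)\geq2^{-q-1}\omega=\beta(\rho_0r_1)^{-q}\quad\text{in }B_{\rho_0r_1}(y).$$
Here $y\in B_1$ and $t_1\in[-1,0]$. Lemma \ref{double_lem} now gives $u(\cdot,T)\geq\e$ in $B_1$, and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AJ} Arya, V.; Julin, V. Harnack inequality for degenerate fully nonlinear parabolic equations. Preprint, 2025.
\bibitem{Bo} Bowman, D. Harnack inequality for non-uniformly elliptic equations in non-divergence form. arXiv:2604.13303.
\bibitem{BK} Byun, S.-S.; Kim, H. Harnack inequality for anisotropic fully nonlinear equations with nonstandard growth. arXiv:2604.07783.
\bibitem{Cab} Cabr\'e, X. Nondivergent elliptic equations on manifolds with nonnegative curvature. {\it Comm. Pure Appl. Math.} {\bf 50} (1997), no. 7, 623--665.
\bibitem{De} Delarue, F. Krylov and Safonov estimates for degenerate quasilinear elliptic PDEs. {\it J. Differential Equations} {\bf 248} (2010), no. 4, 924--951.
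\bibitem{DB1} DiBenedetto, E. On the local behaviour of solutions of degenerate parabolic equations with measurable coefficients. {\it Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} {\bf 13} (1986), no. 3, 487--535.
\bibitem{DB2} DiBenedetto, E. Intrinsic Harnack type inequalities for solutions of certain degenerate parabolic equations. {\it Arch. Rational Mech. Anal.} {\bf 100} (1988), no. 2, 129--147.
\bibitem{DGV} DiBenedetto, E.; Gianazza, U.; Vespri, V. Harnack estimates for quasi-linear degenerate parabolic differential equations. {\it Acta Math.} {\bf 200} (2008), no. 2, 181--209.
\bibitem{EG} Evans, L. C.; Gariepy, R. F. {\em Measure theory and fine properties of functions.} CRC Press, Boca Raton, FL, 1992.
\bibitem{IJS} Imbert, C.; Jin, T.; Silvestre, L. H\"older gradient estimates for a class of singular or degenerate parabolic equations. {\it Adv. Nonlinear Anal.} {\bf 8} (2019), no. 1, 845--867.
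\bibitem{IS} Imbert, C.; Silvestre, L. Estimates on elliptic equations that hold only where the gradient is large. {\it J. Eur. Math. Soc.} {\bf 18} (2016), no. 6, 1321--1338.
\bibitem{KS} Krylov, N. V.; Safonov, M. V. A property of the solutions of parabolic equations with measurable coefficients. {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 44} (1980), no. 1, 161--175.
\bibitem{Ku} Kuusi, T. Harnack estimates for weak supersolutions to nonlinear degenerate parabolic equations. {\it Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} {\bf 7} (2008), no. 4, 673--716.
\bibitem{Le} Le, N. Q. On the Harnack inequality for degenerate and singular elliptic equations with unbounded lower order terms via sliding paraboloids. {\it Commun. Contemp. Math.} {\bf 20} (2018), no. 1, 1750012.
\bibitem{LMM} Loher, A.; Mooney, C.; Mouhot, C.; Niebel, L.; Silvestre, L.; Zhu, Y. An Aleksandrov estimate for kinetic equations with rough coefficients. arXiv:2610.13921.
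\bibitem{M1} Mooney, C. Harnack inequality for degenerate and singular elliptic equations with unbounded drift. {\it J. Differential Equations} {\bf 258} (2015), no. 5, 1577--1591.
\bibitem{M2} Mooney, C. A proof of the Krylov-Safonov theorem without localization. {\it Comm. Partial Differential Equations} {\bf 44} (2019), no. 8, 681--690.
\bibitem{Sa} Savin, O. Small perturbation solutions for elliptic equations. {\it Comm. Partial Differential Equations} {\bf 32} (2007), no. 4-6, 557--578.
\bibitem{LW} Wang, L. On the regularity theory of fully nonlinear parabolic equations. I. {\it Comm. Pure Appl. Math.} {\bf 45} (1992), no. 1, 27--76.
\bibitem{YW} Wang, Y. Small perturbation solutions for parabolic equations. {\it Indiana Univ. Math. J.} {\bf 62} (2013), no. 2, 671--697.
\end{thebibliography}
\end{document}
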